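\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sY}{\mathscr{Y}}
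\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\vb}{\overline{v}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pg}{\mathrm{pg}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}

\title{Nearby cycle cohomology and motives of\\ open Shimura varieties of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an arbitrary Shimura variety of neat level over a $p$-adic field. We show that the points at which its $\ell$-adic automorphic sheaves are potentially unramified form a quasi-compact open subspace, and that this subspace has the same analytic motive as the whole variety. Consequently, for every integral model satisfying the N\'eron--Ogg--Shafarevich criterion, the nearby cycle cohomology is isomorphic to the compactly supported cohomology of the generic fiber. We also obtain the analogue for overconvergent de Rham cohomology. The proof uses the dynamics of Hecke correspondences in place of integral toroidal compactifications.
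\end{abstract}

\section{Introduction}

Let $(G,X)$ be a Shimura datum with reflex field $E$, and $K$ a neat compact open subgroup of $G(\A^\infty)$. Fix a prime $p$ and a place $v$ of $E$ above it. We put $F=E_v$ and write $\Sh_K$ for the Shimura variety over $F$. To understand the action of $\Gal(\Fb/F)$ on the cohomology of an automorphic $\ell$-adic sheaf $\cL$, where $\ell\neq p$, one usually chooses a model $\sS$ of $\Sh_K$ over $\cO_F$ and computes on its geometric special fiber $\sS_{\vb}$. The two fibers are linked by the canonical map
\begin{equation}\label{eq:can}
 H^i_c(\sS_{\vb},R\psi\cL)\longrightarrow H^i_c(\Sh_{K,\Fb},\cL).
\end{equation}

If $\sS$ is proper, this map is bijective. Otherwise its source sees only a quasi-compact piece of the rigid space attached to $\Sh_K$, and cohomology might be lost. Imai and Mieda \cite{IM11} proved that, for unramified PEL data and in the limit over the level at $p$, the kernel and the cokernel of \eqref{eq:can} have no supercuspidal subquotient. In \cite{IM20} they identified the quasi-compact piece intrinsically, as the \emph{potentially good reduction locus}, and extended their theorem to data of preabelian type. Lan and Stroh \cite{LS1,LS2} showed that \eqref{eq:can} is an isomorphism for most known models of PEL or Hodge type, and Wu \cite{Wu} did so for abelian type at all levels. These isomorphisms come from toroidal compactifications of the integral models, and so from the degeneration theory of abelian varieties. For exceptional data, canonical integral models have been constructed at sufficiently large primes (\cite{BST}; see also \cite{MY}).

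Our first aim is to prove the isomorphism with no condition on the datum, the prime or the level. Say that $x\in\Sh_K(\Fb)$ is \emph{potentially good} if the stalk at $x$ of the automorphic sheaf attached to $\Lie G^\ad\otimes\Q_\ell$ is a potentially unramified Galois representation. By a \emph{N\'eron--Ogg--Shafarevich model} we mean a separated $\cO_F$-scheme $\sS$ of finite type with generic fiber $\Sh_K$ such that $\sS(\cO_{\Fb})$ is the set of potentially good points. The usual models of PEL or Hodge type are examples, by the classical criterion for abelian varieties.

\begin{thm}[Theorems \ref{thm:pg} and \ref{thm:nearby}]\label{thm:intro1}
 Let $(G,X)$, $p$ and the neat level $K$ be arbitrary.
 \begin{enumerate}
  \item The set of potentially good points is independent of $\ell\neq p$. It is the set of classical points of a unique quasi-compact open subspace $\Sh_K^\pg$ of the adic space $\Sh_K^\ad$.
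  \item N\'eron--Ogg--Shafarevich models exist. For each of them, \eqref{eq:can} is an isomorphism for every automorphic $\ell$-adic or $\ell$-power torsion sheaf $\cL$ with $\ell\neq p$.
 \end{enumerate}
\end{thm}

Our second aim is to show that this is not special to $\ell$-adic cohomology. By a \emph{cohomology theory} we mean a functor on smooth rigid spaces over $\C_p$ which has \'etale descent, is invariant under the closed disc, and is overconvergent (Definition \ref{def:theory}). We call a finite \'etale covering of $\Sh_{K,\C_p}$ \emph{admissible} if its monodromy groups have order prime to $p$ after pull-back to some level $K'\subset K$. It need not be a congruence covering. The main theorem is as follows.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro2}
 Let $T$ be an admissible covering of $\Sh_{K,\C_p}$, and $T^\pg$ the inverse image of $\Sh_K^\pg$ in $T^\ad$. For every cohomology theory $\cH$, the restriction map $\cH(T^\ad)\to\cH(T^\pg)$ is an isomorphism. The same holds over every quasi-compact open subset of the minimal compactification that is stable under the prime-to-$p$ Hecke correspondences.
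\end{thm}

In particular, $\Sh^\pg_{K,\C_p}$ and $\Sh_{K,\C_p}$ have the same Berkovich motive in the sense of Scholze \cite{Mot}, with integral coefficients. Moreover the overconvergent de Rham cohomology of the former is the de Rham cohomology of the latter. We have not found these statements for arbitrary level at $p$ in the literature, even in the Siegel case. Both prime-to-$p$ conditions are needed: the comparison fails for $\F_p$-coefficients, and for a cyclic covering of degree $p$ of a modular curve.

Three things are not claimed. We do not study the $p$-adic Galois representations at the points of $\Sh_K^\pg$; for preabelian type they are potentially crystalline, and our locus is that of \cite[\S5]{IM20}. We treat de Rham cohomology only with constant coefficients. Finally, \cite{LS1,Wu} also prove sheaf-theoretic statements on their integral compactifications, which we do not consider.

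The obstacle in the general case is that there is no family of abelian varieties whose degeneration describes the complement of $\Sh_K^\pg$. We describe this complement dynamically. Let $h$ be a local height measuring $p$-adic proximity to the boundary, and $\ell\neq p$ an auxiliary prime. The values of $h$ on the $\ell$-Hecke orbit of a point $x$ give a function on the Bruhat--Tits building of $G^\ad(\Q_\ell)$. We show that this function is bounded exactly when $x$ lies in $\Sh_K^\pg$. Otherwise it grows exponentially in a certain direction, and the flow in that direction contracts the region where it is large. Thus the complement of $\Sh_K^\pg$ is covered, in a homologically trivial pattern, by Hecke translates of a small neighborhood of the boundary. Removing one small neighborhood does not change the cohomology, and the theorem follows.

Several ingredients have precedents. Parabolic subgroups are attached to the Galois representations of points in \cite{IM11,IM20}. Monodromy at the boundary is used to detect good reduction at large primes in \cite{BST,MY}. The statement on small neighborhoods rests on Kiehl's tubular neighborhoods \cite{Kie}, and is a variant of results of Huber \cite{Hub98} and Ito \cite{Ito} on \'etale cohomology. Our use of $h$ imitates the escape rate in polynomial dynamics.

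The paper is organized as follows. Section 2 introduces cohomology theories and treats small neighborhoods of a divisor. In Section 3 we estimate $h$ on Hecke orbits and construct $\Sh_K^\pg$. Section 4 contains the main theorem and its proof. In Section 5 we apply it to nearby cycles, motives and de Rham cohomology, and give the two counterexamples.

\bigbreak
\noindent{\bfseries Notation}\quad
We write $\C_p$ for the completion of $\Fb$, and $\nu$ for the additive valuation with $\nu(p)=1$. A \emph{valued field} is an extension of $F$ which is complete for a real valuation extending $\nu$; this valuation is also denoted by $\nu$. Hecke operators act on the right. The derived $\infty$-category of abelian groups is denoted by $\mathcal{D}(\Z)$. An inverse system of groups is \emph{pro-zero} if each term receives the zero map from some later term.

\section{Rigid geometry and cohomology theories}
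\subsection{Notation for analytic spaces}
For a variety $V$ over $F$ or $\C_p$, let $V^\ad$ and $V^\an$ be the associated adic space and Berkovich space. There is a continuous surjection $V^\ad\to V^\an$. By taking inverse images, we regard open subsets of $V^\an$ as open subspaces of $V^\ad$.

The image $Q^\an$ of a quasi-compact open subset $Q\subset V^\ad$ is compact, and its classical points are dense in it. Every compact subset of $V^\an$ has a basis of neighborhoods of this form. An inclusion between quasi-compact open subsets of $V^\ad$ can be tested on classical points \cite[Corollary 4.3]{Hub93}. If $T$ maps to $V$ and $Z\subset V^\ad$ is open, $T_Z$ denotes the inverse image of $Z$ in the adic space of $T$.

For rational numbers $a\le b$, let $A[a,b]$ be the annulus $\lvert p\rvert^b\le\lvert t\rvert\le\lvert p\rvert^a$ over $\C_p$. The closed unit disc is denoted by $\mathbb{B}$.

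\subsection{Cohomology theories}
\begin{defn}\label{def:theory}
 A \emph{cohomology theory} is a contravariant functor $\cH$ from separated smooth rigid spaces over $\C_p$ to $\mathcal{D}(\Z)$ with the following properties.
 \begin{itemize}
  \item[(H1)] It is a sheaf for the \'etale topology.
  \item[(H2)] The map $\cH(V)\to\cH(V\times\mathbb{B})$ is an isomorphism for every $V$.
  \item[(H3)] If $V$ is a smooth variety and $Q\subset V^\ad$ is quasi-compact open, then $\varinjlim_U\cH(U)\to\cH(Q)$ is an isomorphism, where $U$ runs through the open neighborhoods of $Q^\an$ in $V^\an$.
 \end{itemize}
\end{defn}

In the situation of (H3), let $(Q_j)$ be a filtered decreasing family of quasi-compact open subsets with $\bigcap_jQ_j^\an=Q^\an$. Every neighborhood of $Q^\an$ contains some $Q_j^\an$, so (H3) gives
\begin{equation}\label{eq:cont}
 \varinjlim_j\cH(Q_j)\cong\cH(Q).
\end{equation}

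\begin{exa}\label{exa:theories}
 \begin{enumerate}
  \item For a finite abelian group $\Lambda$ of order prime to $p$, the \'etale cohomology $R\Gamma(-,\Lambda)$ is a cohomology theory. See \cite[\S6]{dJvdP} for (H2), and \cite[\S4.3]{Ber} together with \cite[Theorem 8.3.5]{Hub96} for (H3).
  \item An object of Scholze's category $\mathcal{D}^{\mathrm{eff}}_{\mathrm{mot}}(\C_p)$ is by definition a $\mathcal{D}(\Z)$-valued arc-sheaf on Banach $\C_p$-algebras which is invariant under the disc and finitary, that is, commutes with filtered colimits \cite{Mot}. Each such object gives a cohomology theory. Indeed, \'etale coverings are arc-coverings. By descent, (H3) reduces to the case where $Q$ is affinoid and $Q^\an$ has a basis of affinoid neighborhoods, and it then follows from finitariness.
  \item Vezzani \cite{Vez} proved that the de Rham cohomology of smooth dagger spaces \cite{GK} factors, via the passage to the associated rigid space, through a functor satisfying (H1) and (H2). This is overconvergent de Rham cohomology. It satisfies (H3), because the de Rham complex for the dagger structure on $Q$ induced by $V$ is the colimit of those of the neighborhoods of $Q^\an$.
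 \end{enumerate}
\end{exa}

\subsection{Coverings near a normal crossings divisor}
We call a finite \'etale morphism a \emph{prime-to-$p$ covering} if, over each connected component of the base, it is split by a Galois covering of degree prime to $p$. Such coverings are stable under base change and composition. In this subsection $\cH$ is any cohomology theory.

We shall use twice the following fact. A finite \'etale (resp.\ quasi-compact separated \'etale) space over a cofiltered limit of affinoids descends to a finite stage, and so do morphisms between such spaces. Here the limit is formed in diamonds; see \cite[Proposition 11.23, Lemma 15.6]{Dia}.

\begin{lem}\label{lem:annulus}
 Let $V$ be a separated smooth rigid space, $a\le b\le b'$ rational numbers, and $T\to V\times A[a,b']$ a prime-to-$p$ covering. Then $\cH(T)\to\cH(T_{V\times A[a,b]})$ is an isomorphism.
\end{lem}

\begin{proof}
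 The disc $\lvert t\rvert\le\lvert p\rvert^a$ is covered by $A[a,b]$ and the disc $\lvert t\rvert\le\lvert p\rvert^b$, which meet in $A[b,b]$. Hence (H1) and (H2) give $\cH(V\times A[a,b])\cong\cH(V\times A[b,b])$. Inverting $t$, we also get $\cH(V\times A[a,b])\cong\cH(V\times A[a,a])$. The same holds for $b'$. This proves the lemma for the trivial covering. It follows for the Kummer coverings $t=s^m$ as well, since these are again products of $V$ with annuli.

 Over an algebraically closed field, a prime-to-$p$ covering of an annulus is a disjoint union of Kummer coverings \cite[Theorem 6.3.5]{Ber}. A geometric point of $V$ is the limit of its affinoid \'etale neighborhoods. So $T$ becomes a disjoint union of Kummer coverings over each member of an \'etale covering of $V$, and hence over all fiber products of these members. We conclude by (H1).
\end{proof}

Let $V$ be a smooth quasi-projective variety over $\C_p$. We say that an open subset $Z\subset V^\ad$ is \emph{extendable} if $Z=V^\ad\cap Z'$, where $Z'$ is a quasi-compact open subset of the adic space of some compactification of $V$.

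\begin{prop}\label{prop:collar}
 Let $Z\subset V^\ad$ be extendable. Every quasi-compact subset of $V^\ad$ is contained in a quasi-compact open subset $W$ such that $\cH(T_Z)\to\cH(T_{Z\cap W})$ is an isomorphism for all prime-to-$p$ coverings $T\to V$.
\end{prop}

\begin{proof}
 By resolution of singularities, we may assume that the compactification $\overline{V}$ is smooth and projective, and that the boundary $D_1\cup\dots\cup D_r$ is a strict normal crossings divisor. Give each $\cO(D_i)$ the metric defined by an integral model. Below, $t_i$ denotes a local equation of $D_i$ such that $\lvert t_i\rvert$ is the norm of the canonical section. For $\mathbf{R}\in\Z_{\ge0}^r$, let $W(\mathbf{R})$ be the locus where $\lvert t_i\rvert\ge\lvert p\rvert^{R_i}$ for all $i$. These quasi-compact open subsets exhaust $V^\ad$, so $\cH(T_Z)=\varprojlim_{\mathbf{R}}\cH(T_{Z\cap W(\mathbf{R})})$. It suffices to find $R_0$, independent of $T$, such that the transition maps are isomorphisms once all $R_i\ge R_0$. We may increase one entry $R_i$ at a time, say to $R_i'$.

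 Cover $Z'$ by finitely many affinoids $Q$, each with an \'etale map to an affine space, such that the $t_j$ exist on $Q$ and those which are not units are distinct coordinates of this map. Finite intersections of such affinoids are of the same kind. By (H1) we may therefore assume $Z'=Q$. If $t_j$ is a unit on $Q$, the condition on $t_j$ is vacuous for large $R_0$. So we discard these $j$, and we may assume that $t_i$ is a coordinate.

 Put $Q_0=Q\cap D_i$. Both $Q$ and the product of $Q_0$ with a $t_i$-disc are \'etale over a large closed polydisc, and they have the same restriction to $t_i=0$. Hence, for large $R_0$, they are isomorphic over the region $\lvert t_i\rvert\le\lvert p\rvert^{R_0}$ of the polydisc (cf.\ \cite[Theorem 1.18]{Kie}). In this region the inclusion $Q\cap W(\mathbf{R})\subset Q\cap W(\mathbf{R}')$ becomes
 \[
  Q_1\times A[R_0,R_i]\subset Q_1\times A[R_0,R'_i],
 \]
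 where $Q_1\subset Q_0$ is defined by the conditions on the $t_j$ with $j\neq i$. Lemma \ref{lem:annulus} applies to it. In the region $\lvert t_i\rvert\ge\lvert p\rvert^{R_0}$ the inclusion is an equality. The Mayer--Vietoris sequence for the two regions finishes the proof.
\end{proof}

\section{Hecke orbits on Shimura varieties}\label{sec:orbits}
\subsection{Notation for Shimura varieties}
Until Theorem \ref{thm:pg} we assume that $G$ is adjoint, and we allow $F$ to be any finite extension of $E_v$. Fix a prime $\ell\neq p$ and put $\fg=\Lie G\otimes\Q_\ell$. Choose a lattice in $\fg$, and let $\lVert\cdot\rVert$ be the operator norm on $\mathrm{End}(\fg)$. This algebra contains $G(\Q_\ell)$ and $\fg$ through the adjoint representation. For $n\ge2$ put
\[
 K_n=\{g\in G(\Q_\ell)\mid\lVert g-1\rVert\le\ell^{-n}\}.
\]
Then $K_2$ is a torsion-free pro-$\ell$ group, $K_n$ is normal in it, and $\lVert\log g\rVert=\lVert g-1\rVert$ for $g\in K_2$.

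Fix a compact open subgroup $K^\ell\subset G(\A^{\infty,\ell})$. For an open subgroup $K'\subset K_2$, the level $K'K^\ell$ is neat, and we write $S_{K'}=\Sh_{K'K^\ell}$. Put $S_n=S_{K_n}$, $S=S_2$ and $\widetilde{S}=\varprojlim_nS_n$. The group $G(\Q_\ell)$ acts on the $F$-scheme $\widetilde{S}$, and $\widetilde{S}\to S$ is a $K_2$-torsor. If $V$ is a connected $S$-scheme, a geometric point $x$ of $V\times_S\widetilde{S}$ defines a monodromy homomorphism $\rho_x\colon\pi_1(V)\to K_2$ by $\gamma x=x\rho_x(\gamma)$.

Let $S^*_{K'}$ be the minimal compactification. We recall the following facts in characteristic $0$ (\cite{BB}, \cite[Proposition 3.4]{Mum}, \cite[Chapters 6, 8, 12]{Pink}). For $g^{-1}K'g\subset K''$, the Hecke map $[g]\colon S_{K'}\to S_{K''}$ extends to a finite surjection $S^*_{K'}\to S^*_{K''}$, under which the inverse image of the boundary is the boundary. The canonical bundles of the $S_{K'}$ extend to ample line bundles on the $S^*_{K'}$, compatibly with pull-back by all these maps. We denote by $\mathcal{I}$ the ideal of the reduced boundary of $S^*$.

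\begin{lem}\label{lem:boundary}
 There is $c_0>0$ with the following property. Let $k$ be an extension field of $F$, and $z\colon\Spec k[[t]]\to S^*$ an $F$-morphism with $z^{-1}\mathcal{I}\cdot k[[t]]=(t^m)$, where $1\le m<\infty$. If the generic point of $z$ lifts to $S_n(k((t)))$, then $m\ge c_0\ell^n$.
\end{lem}

\begin{proof}
 We may assume that $k$ is algebraically closed. Fix a smooth projective toroidal compactification in characteristic $0$, with normal crossings boundary (\cite{AMRT}, \cite{Pink}). It dominates $S^*$. Over $\C$, the logarithms of the local monodromies around the branches through a boundary stratum are the generators of a smooth rational cone in $\Lie G$. They are linearly independent over $\Q$, hence over $\Q_\ell$.

 Lift $z$ to this compactification, and let $a_j$ be its intersection multiplicities with the branches through the closed point. We have $1\le a_j\le m$. The monodromy group over $k((t))$ is topologically generated by a $K_2$-conjugate of $\exp(\sum_ja_jN_j)$, where $(N_j)$ is one of finitely many linearly independent families in $\fg$. The hypothesis says that $\lVert\sum_ja_jN_j\rVert\le\ell^{-n}$. So $\lvert a_j\rvert_\ell\le c_0^{-1}\ell^{-n}$ for a constant $c_0>0$, and $m\ge a_j\ge c_0\ell^n$.
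\end{proof}

Let $\omega$ be a power of the extended canonical bundle such that $\omega$ is very ample on $S^*$ and $\mathcal{I}\omega$ is generated by finitely many global sections $s_j$. Choose a flat projective model $\mathscr{M}$ of $S^*$ over $\cO_F$ to which $\omega$ extends, and scale the $s_j$ so that they extend too. The model gives a continuous metric on $\omega$. With respect to it we put
\[
 h(x)=\min_j\nu(s_j(x))\in[0,\infty].
\]
This function is continuous on $(S^*)^\an$, and is infinite exactly on the boundary. For an integer $R$, the set $\{h\le R\}$ comes from a quasi-compact open subset of $S^\ad$. We also regard $h$ as a function on the compact Hausdorff space
\[
 \cX=\varprojlim_n(S_n^*)^\an.
\]
The group $G(\Q_\ell)$ acts continuously on $\cX$, and the image of $\widetilde{S}(\Fb)$ is dense.

For $g\in G(\Q_\ell)$, consider the maps $[1]$ and $[g]$ from $S^*_{K_2\cap gK_2g^{-1}}$ to $S^*$. They give two continuous metrics on the same line bundle. Let $b(g)<\infty$ be the maximum of the absolute difference of the corresponding valuations. Then $b$ vanishes on $K_2$ and $b(gg')\le b(g)+b(g')$. In particular $b$ is bounded on compact sets. Moreover, the two pull-backs of $\mathcal{I}$ have the same radical. Hence for every compact $\Sigma\subset G(\Q_\ell)$ there is $c_\Sigma\ge1$ such that
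\begin{equation}\label{eq:distort}
 h(xg)+1\le c_\Sigma\,(h(x)+1)\qquad(x\in\cX,\ g\in\Sigma).
\end{equation}

\subsection{Monodromy on an alteration}
Apply \cite[Theorem 6.5]{dJ} to each irreducible component of $\mathscr{M}$. We obtain a projective surjection $f\colon\sY\to\mathscr{M}$, with $\sY$ regular and flat over $\cO_F$, such that the complement of $Y=f^{-1}(S)$ in $\sY$ is a strict normal crossings divisor. Let $D_i$ be its irreducible components. We call $i$ \emph{vertical} if $D_i$ lies in the special fiber, and \emph{horizontal} otherwise. For vertical $i$ put $e_i=\ord_{D_i}(p)$, and let $e_{\max}$ be the largest $e_i$.

For $y\in Y^\an$ put $\delta_i(y)=\nu(t_i(y))$, where $t_i$ is an equation of $D_i$ near the specialization of $y$. These functions are continuous and non-negative. Let $\delta_\hor$ be the sum of the horizontal $\delta_i$. The sections $f^*s_j$ vanish on the horizontal components, and their common zero locus lies in $\bigcup_iD_i$. Therefore, for a constant $c_1>0$,
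\begin{equation}\label{eq:delta}
 \sum_{i\text{ vertical}}e_i\delta_i=1,\qquad\delta_\hor\le h\circ f\le c_1(\delta_\hor+1).
\end{equation}

Let $u$ be a geometric point of $\sY$, and $J$ the set of $i$ with $u\in D_i$. Let $\cO_u$ be the strict henselization at $u$, and put $Y_u=\Spec\cO_u\times_{\sY}Y$. By Abhyankar's lemma \cite[Expos\'e XIII, \S5]{SGA1}, the maximal pro-$\ell$ quotient of $\pi_1(Y_u)$ is $\Z_\ell(1)^J$. Choose a generator of $\Z_\ell(1)$. A geometric point of $Y_u\times_S\widetilde{S}$ then gives commuting generators $\exp N_i\in K_2$ $(i\in J)$ of the monodromy group, with $N_i\in\fg$.

This description is compatible with generalization of $u$. Consequently only finitely many families $(N_i)_{i\in J}$ occur, up to simultaneous $K_2$-conjugation and a common factor in $\Z_\ell^\times$. Also, whether $N_i$ vanishes depends only on $i$. We call $i$ \emph{ramified} if $N_i\neq0$, and write $\delta_\ver$ for the sum of $\delta_i$ over the ramified vertical $i$.

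\begin{lem}\label{lem:positive}
 Let $m_i$ $(i\in J)$ be non-negative integers, not all zero, with $m_i=0$ for vertical $i$. Then $\sum_im_iN_i\neq0$. In particular, every horizontal $i$ is ramified.
\end{lem}

\begin{proof}
 The $t_i$ with $m_i>0$ generate a prime ideal of $\cO_u$ that does not contain $p$. The completed local ring at this prime is a power series ring in these $t_i$ over a field $k\supset F$. The substitution $t_i=t^{m_i}$ gives an arc over $\overline{k}$ as in Lemma \ref{lem:boundary}, with monodromy generated by $\exp(\sum_im_iN_i)$. By that lemma, it cannot lift to every $S_n$.
\end{proof}

\begin{defn}
 An \emph{inertial point of index $e$} consists of a valued field $\Omega$, with value group $e^{-1}\Z$ and separably closed residue field, and a point $x\in\widetilde{S}(\overline{\Omega})$ whose image in $S$ is $\Omega$-rational. We put $\Gamma_x=\rho_x(\Gal(\overline{\Omega}/\Omega))\subset K_2$.
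\end{defn}

If $g^{-1}\Gamma_xg\subset K_2$, then $xg$ is an inertial point over the same field, and $\Gamma_{xg}=g^{-1}\Gamma_xg$. If the image of $x$ in $S$ lifts to $y\in Y(\Omega)$, Kummer theory at the specialization of $y$ shows that
\begin{equation}\label{eq:inertia}
 \Gamma_x\text{ is topologically generated by }\exp\Bigl(\sum_{i\in J}e\,\delta_i(y)N_i\Bigr).
\end{equation}
For $n\ge2$ we define
\[
 \mu(n)=\inf\bigl(\{c_0\ell^n\}\cup\{h(x)\mid x\text{ inertial of index}\le e_{\max},\ 1\neq\Gamma_x\subset K_n\}\bigr).
\]

The next inequality is the key estimate. It says that a Hecke operator which makes the monodromy $\ell$-adically small moves the point $p$-adically close to the boundary.

\begin{lem}\label{lem:basic}
 Let $x\in\widetilde{S}(\Fb)$ and $y\in Y(\Fb)$ have the same image in $S$. Let $u$ be the specialization of $y$, and $(N_i)_{i\in J}$ the family defined by $(y,x)$. Let $g\in G(\Q_\ell)$ and $n\ge2$ satisfy $\lVert\Ad(g^{-1})N_i\rVert\le\ell^{-n}$ for all $i\in J$. Then
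 \[
  h(xg)\ge c_0\ell^n\delta_\hor(y)+\mu(n)\delta_\ver(y)-2b(g).
 \]
\end{lem}

\begin{proof}
 The monodromy group of $Y_u$ lies in $K'=K_2\cap gK_ng^{-1}$. So $f$ lifts to a map $Y_u\to S_{K'}$ sending $y$ to the image of $x$. Let $f_g\colon Y_u\to S$ be its composite with $[g]$. It factors through $S_n$, and sends $y$ to the image of $xg$.

 We have $f_g^*\omega\cong f^*\omega$ on $Y_u$. Choose a generator of $f^*\omega$ over $\cO_u$. Then the sections $f_g^*s_j$ become functions $\phi_j$ on $Y_u$. For every point $z$ of $Y_u$ with values in a valued field, such that $z$ maps $\cO_u$ into the valuation ring, the definition of $b(g)$ gives
 \begin{equation}\label{eq:metric}
  \bigl\lvert\min_j\nu(\phi_j(z))-h(f_g(z))\bigr\rvert\le b(g).
 \end{equation}
 Put $m_i=\min_j\ord_{t_i}\phi_j$ for $i\in J$. We bound these integers from below.

 Suppose that $i$ is horizontal. The completed local ring of $\cO_u$ at $(t_i)$ has the form $k[[t]]$, and the map $Y_u\to S_{K'}$ extends to a map from its spectrum to $S^*_{K'}$. The closed point goes to the boundary. Since the identification of line bundles holds on $S^*_{K'}$, the pull-back of $\mathcal{I}$ by $f_g$ is $(t^{m_i})$. Thus $m_i\ge c_0\ell^n$ by Lemma \ref{lem:boundary}.

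 Suppose that $i$ is vertical. The completed strict henselization of $\cO_u$ at $(t_i)$, with the valuation $e_i^{-1}\ord_{t_i}$, gives a point $z_i$ to which \eqref{eq:metric} applies. Thus $m_i\ge e_i\bigl(h(f_g(z_i))-b(g)\bigr)$. We always have $h(f_g(z_i))\ge0$. If $i$ is ramified, $f_g(z_i)$ underlies an inertial point of index $e_i$ whose monodromy group is non-trivial and contained in $K_n$. In that case $h(f_g(z_i))\ge\mu(n)$.

 The ring $\cO_u$ is factorial, and the $t_i$ are distinct primes in it. So every $\phi_j$ lies in $(\prod_it_i^{m_i})\cO_u$, and $\nu(\phi_j(y))\ge\sum_im_i\delta_i(y)$. Now insert the bounds on $m_i$, use the first formula of \eqref{eq:delta}, and apply \eqref{eq:metric} at $y$.
\end{proof}

\subsection{Expanding directions}
Let $P$ be the group of $\Q_\ell$-points of a minimal parabolic subgroup of $G_{\Q_\ell}$, and $\fu$ the Lie algebra of its unipotent radical. Choose a maximal split torus in this parabolic, and a cocharacter $w$ of the torus with negative weights on $\fu$. Put $a=w(\ell)$. Then $\Ad(a^{-n})$ has norm $O(\ell^{-n})$ on $\fu$. As $G(\Q_\ell)/P$ is compact, we can fix a compact subset $\Sigma\ni1$ with
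\[
 \Sigma=\Sigma^{-1}=K_2\Sigma K_2,\qquad G(\Q_\ell)=\Sigma P=P\Sigma.
\]

For $x\in\widetilde{S}(\Fb)$, the homomorphism $\rho_x$ is defined on an open subgroup of $\Gal(\Fb/F)$. Let $\chi$ be the $\ell$-adic cyclotomic character, and put
\[
 \fu_x=\{N\in\fg\mid\Ad(\rho_x(\sigma))N=\chi(\sigma)N\text{ for all $\sigma$ in some open subgroup}\}.
\]
This is a subspace of $\fg$, and $\fu_{xg}=\Ad(g^{-1})\fu_x$.

\begin{lem}\label{lem:parabolic}
 \begin{enumerate}
  \item The elements $N_i$ of Lemma \ref{lem:basic} lie in $\fu_x$.
  \item There is $k\in\Sigma$ such that $\fu_{xk}\subset\fu$.
 \end{enumerate}
\end{lem}

\begin{proof}
 The stabilizer of $y$ in $\Gal(\Fb/F)$ acts on $\pi_1(Y_u,y)$ by transport of structure. It acts on the quotient $\Z_\ell(1)^J$ through $\chi$. On $\pi_1(S,f(y))$ it acts by conjugation through the decomposition group. This proves i).

 Since $\fu_x$ is finite-dimensional, there is $\sigma$ such that $q=\chi(\sigma)$ is not a root of unity and $\theta=\Ad(\rho_x(\sigma))$ acts on $\fu_x$ by $q$. Then $\bigoplus_{m\ge1}\ker(\theta-q^m)$ is a Lie subalgebra containing $\fu_x$. Its elements are nilpotent, because they multiply the generalized eigenvalues of $\theta$ by positive powers of $q$. It is therefore the Lie algebra of a unipotent $\Q_\ell$-subgroup. Such a subgroup is $G(\Q_\ell)$-conjugate into the unipotent radical of a fixed minimal parabolic \cite[\S8]{BT}. Since $P$ normalizes $\fu$, ii) follows.
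\end{proof}

Let $x$ and $y$ be as in Lemma \ref{lem:basic}, and let $k\in\Sigma$ satisfy $\fu_{xk}\subset\fu$. We have $\lVert N_i\rVert\le1$. Hence there are constants $n_0\in\Z_{\ge0}$ and $c_2$, independent of $x$, $y$ and $k$, such that $\lVert\Ad(a^{-n}k^{-1})N_i\rVert\le\ell^{n_0-n}$ and $2b(ka^n)\le c_2n$ for $n\ge1$. Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:escape}
 h(xka^n)\ge c_0\ell^{n-n_0}\delta_\hor(y)+\mu(n-n_0)\delta_\ver(y)-c_2n\qquad(n\ge n_0+2).
\end{equation}

Let $\cA\subset\cX$ be the closure of the image of $\{x\in\widetilde{S}(\Fb)\mid\fu_x\subset\fu\}$.

\begin{prop}\label{prop:expand}
 \begin{enumerate}
  \item The set $\cA$ is stable under $P$. For every $x\in\cX$ there is $k\in\Sigma$ with $xk\in\cA$.
  \item There are a positive power $\alpha$ of $a$ and a constant $B\ge0$ such that
  \[
   h(x\alpha)-B\ge2\,(h(x)-B)\qquad(x\in\cA).
  \]
 \end{enumerate}
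\end{prop}

\begin{proof}
 Stability under $P$ is clear. The set $\cA\Sigma$ is compact, and it is dense by Lemma \ref{lem:parabolic} ii). This proves i).

 Choose $n\ge n_0+2$ with $c_0\ell^{n-n_0}\ge2c_1$. Put $\alpha=a^n$ and $B=c_0\ell^{n-n_0}+c_2n$. If $x\in\widetilde{S}(\Fb)$ and $\fu_x\subset\fu$, then \eqref{eq:escape} with $k=1$ and \eqref{eq:delta} give $h(x\alpha)\ge2h(x)-B$. This extends to $\cA$ by continuity.
\end{proof}

So far we have used only the horizontal term of \eqref{eq:escape}. To use the vertical term, we must know that $\mu(n)$ outgrows the error $c_2n$. We prove this by running $\alpha$ backwards.

\begin{lem}\label{lem:growth}
 We have $\mu(n)/n\to\infty$ as $n\to\infty$.
\end{lem}

\begin{proof}
 Throughout, $x$ is an inertial point of index at most $e_{\max}$ with $\Gamma_x\neq1$. First we find $n_1\ge2$ such that $h(x)\le B+1$ implies $\Gamma_x\not\subset K_{n_1}$.

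 By noetherian induction there is $d$ such that every field-valued point of $S$ lifts to $Y$ after an extension of degree at most $d$. Such an extension replaces $\Gamma_x$ by a subgroup of finite index, which is non-trivial because $K_2$ is torsion-free. If $h(x)\le B+1$, then by \eqref{eq:delta} and \eqref{eq:inertia} this subgroup is generated by $\exp(\sum_im_iN_i)$, with integers $0\le m_i\le de_{\max}(B+1)$. The norm of $\sum_im_iN_i$ has only finitely many possible values. We choose $n_1$ so that $\ell^{-n_1}$ is smaller than the non-zero ones.

 Now suppose $\Gamma_x\subset K_n$. Take $k\in\Sigma$ with $xk\in\cA$, and the least integer $m\ge0$ with $2^m\ge c_\Sigma(h(x)+1)$. Put $g=k\alpha^{-m}$. By Proposition \ref{prop:expand} and \eqref{eq:distort},
 \[
  h(xg)-B\le2^{-m}(h(xk)-B)\le1.
 \]
 Conjugation by $g^{-1}$ multiplies norms by at most $\ell^{c_3(m+1)}$, for a constant $c_3>0$. If $n\ge n_1+c_3(m+1)$, then $xg$ is an inertial point of the same index with $1\neq\Gamma_{xg}\subset K_{n_1}$. This contradicts the choice of $n_1$. Hence $n<n_1+c_3(m+1)$. So $h(x)+1$ is bounded below by an exponentially growing function of $n$.
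\end{proof}

\subsection{The potentially good reduction locus}
\begin{prop}\label{prop:bounded}
 Let $y\in Y^\an$, and let $x\in\cX$ lie over $f(y)$. The following are equivalent:
 \begin{itemize}
  \item[(a)] $h$ is bounded on the orbit $xG(\Q_\ell)$;
  \item[(b)] $\delta_\hor(y)+\delta_\ver(y)=0$.
 \end{itemize}
 If $y$ is classical, they are also equivalent to
 \begin{itemize}
  \item[(c)] $f(y)$ is potentially good with respect to $\ell$.
 \end{itemize}
\end{prop}

\begin{proof}
 For classical $y$ and $n\ge n_0+2$, \eqref{eq:escape} gives
 \[
  \max_{k\in\Sigma}h(xka^n)\ge\mu(n-n_0)\bigl(\delta_\hor(y)+\delta_\ver(y)\bigr)-c_2n.
 \]
 The left hand side is a maximum of finitely many continuous functions of $x$, and it is $K_2$-invariant. So it is a continuous function of $f(y)$. By density the inequality holds for all $y\in Y^\an$. Lemma \ref{lem:growth} now shows that (a) implies (b).

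 Let $y$ be classical. By \eqref{eq:inertia}, condition (c) is equivalent to $\sum_{i\in J}\delta_i(y)N_i=0$. Thus (b) implies (c). Let $L\subset\Q^J$ be the space of rational linear relations among the $N_i$. Under (c), the vector $(\delta_i(y))_{i\in J}$ lies in the rational polyhedron
 \[
  \{(d_i)\in L\otimes_\Q\R\mid d_i\ge0\text{ for all $i$},\ d_i\le1\text{ for vertical $i$}\}.
 \]
 Its recession cone is rational, and has no non-zero rational point by Lemma \ref{lem:positive}. Hence the polyhedron is bounded. Only finitely many such polyhedra occur. So by \eqref{eq:delta} there is a constant $c_4$ with $h\le c_4$ at all potentially good points. As (c) is Hecke invariant, it implies that $h\le c_4$ on the whole orbit.

 This last condition is closed in $y$, and the classical points are dense in the locus (b). Therefore (b) implies (a) for every $y$.
\end{proof}

\begin{thm}\label{thm:pg}
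 For every Shimura datum and every neat level $K$, there is a unique quasi-compact open subset $\Sh_K^\pg\subset\Sh_K^\ad$ whose classical points are the potentially good points. It is independent of $\ell\neq p$. It is compatible with inverse images under Hecke maps and under the maps to the adjoint Shimura varieties.

 In the adjoint setting above, the inverse image of $(S^\pg)^\an$ in $\cX$ consists of the points on whose orbit $h$ is bounded.
\end{thm}

\begin{proof}
 Uniqueness and the compatibilities can be checked on classical points. We first construct $S^\pg$. Let $Y^\circ\subset\sY_F^\ad$ be the set of points specializing outside the ramified $D_i$. It is a quasi-compact open subset of $Y^\ad$, and $(Y^\circ)^\an$ is the locus (b) of Proposition \ref{prop:bounded}. By that proposition, the two inverse images of $Y^\circ$ in $(\sY_F\times_{S^*}\sY_F)^\ad$ have the same classical points, so they coincide. Thus $Y^\circ=f^{-1}(f(Y^\circ))$. The map $\sY_F^\ad\to(S^*)^\ad$ is closed and surjective, so $S^\pg=f(Y^\circ)$ is open and quasi-compact. Proposition \ref{prop:bounded} identifies its classical points and gives the last assertion.

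 For a general datum, choose an open subgroup $K'\subset K$ whose image in $G^\ad(\A^\infty)$ lies in a group of the form $K_2K^\ell$. Take the inverse image of $S^\pg$ under the finite map $\Sh_{K'}\to S$, and then its image under the finite \'etale surjection $\Sh_{K'}\to\Sh_K$. This has the required properties.

 It suffices to prove the independence of $\ell$ in the adjoint case. Suppose that a classical point of $S$ is potentially good with respect to another prime $\ell'\neq p$. Then so are its $\ell$-Hecke translates. They all lie in the quasi-compact set constructed for $\ell'$, on which $h$ is bounded. By Proposition \ref{prop:bounded}, the point is potentially good with respect to $\ell$. The converse follows by symmetry.
\end{proof}

\section{Cohomology of Shimura varieties}
\subsection{Statement of main theorem}
Let $(G,X)$ be any Shimura datum and $K$ a neat level. Recall that a finite \'etale covering of $\Sh_{K,\C_p}$ is admissible if its pull-back to some $\Sh_{K',\C_p}$ is a prime-to-$p$ covering. We say that an open subset $Z\subset\Sh^\ad_{K,\C_p}$ is \emph{Hecke stable} if, for every $g\in G(\A^{\infty,p})$, its inverse images under $[1]$ and $[g]$ at level $K\cap gKg^{-1}$ coincide. We put $Z^\pg=Z\cap\Sh^\pg_{K,\C_p}$.

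\begin{thm}\label{thm:main}
 Let $T\to\Sh_{K,\C_p}$ be an admissible covering, and $Z\subset\Sh^\ad_{K,\C_p}$ an extendable Hecke stable open subset. For every cohomology theory $\cH$, the restriction map
 \[
  \cH(T_Z)\longrightarrow\cH(T_{Z^\pg})
 \]
 is an isomorphism.
\end{thm}

The main example of $Z$ is the whole space. In the Siegel case one may also take the ordinary locus, or its neighborhoods defined by the Hasse invariant.

\subsection{A covering indexed by the building}
In this subsection $G$ is adjoint, and we use the notation of Section \ref{sec:orbits}. Put
\[
 \cU(R)=\{x\in\cX\mid h(x)>R\},\qquad\cE=\{x\in\cX\mid\textstyle\sup_gh(xg)=\infty\}.
\]
By Theorem \ref{thm:pg}, $\cE$ is the open complement of the potentially good locus in $\cX$. From now on $R$ and $R'$ denote integers greater than $c_\Sigma(B+1)$. If $x\in\cU(R)$ and $xk\in\cA$ with $k\in\Sigma$, then $h(xk)>B$, so $h(xk\alpha^n)\to\infty$. Hence $\cU(R)\subset\cE$.

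Let $\cB$ be the Bruhat--Tits building of $G(\Q_\ell)$, barycentrically subdivided. It is a finite-dimensional locally finite simplicial complex with a complete CAT(0) metric $d$, on which $G(\Q_\ell)$ acts properly and cocompactly by isometries \cite{Tits}. Choose a point $o$ in the apartment of our maximal split torus. The element $\alpha$ acts on this apartment by a translation.

Fix a subgroup $G'\subset G(\Q_\ell)$ of finite index. Take $r$ larger than $d(o,\alpha o)$ and than the diameters of the simplices, and so large that every point of $\cB$ is within distance $r$ of each of the orbits $G'o$ and $Po$. For each vertex $\beta$ choose $g_\beta\in G'$ with $d(\beta,g_\beta o)\le r$. For $x\in\cX$, let $\cB_x(R)$ be the full subcomplex of $\cB$ on the vertices $\beta$ with $h(xg_\beta)>R$.

\begin{lem}\label{lem:building}
 For every $R$ there is $R'\ge R$ such that, for all $x\in\cE$, the complex $\cB_x(R')$ is non-empty and its inclusion into $\cB_x(R)$ is zero on reduced homology.
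\end{lem}

\begin{proof}
 Put $H(g)=h(xg)+1$. By properness of the action and \eqref{eq:distort}, for every $s$ there is $c(s)\ge1$, independent of $x$, such that
 \begin{equation}\label{eq:coarse}
  H(g)\le c(s)H(g')\quad\text{whenever }d(go,g'o)\le s.
 \end{equation}
 As $\sup H=\infty$, all the complexes $\cB_x(R')$ are non-empty. This settles the case where $\cB$ is a point, so we assume $\alpha o\neq o$. Put $c=c(4r)$, and take $R'\ge c^2(R+B+1)$.

 Choose $k$ with $xk\in\cA$. The points $k\alpha^no$ $(n\ge0)$ lie on a geodesic ray; let $\xi$ be its end. For $t\ge0$, let $\Phi_t\colon\cB\to\cB$ move each point the distance $t\,d(o,\alpha o)$ along the ray from it to $\xi$. This is a homotopy with $\Phi_0=\mathrm{id}$, and each $\Phi_t$ is $1$-Lipschitz \cite[II.2.2, II.8.2]{BH}. For $q\in P$ the sequence $\alpha^{-n}q\alpha^n$ $(n\ge0)$ is bounded. So the ray through the points $kq\alpha^no$ also ends at $\xi$, and
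 \[
  \Phi_n(kqo)=kq\alpha^no.
 \]

 We claim that $\Phi_t$ maps $\cB_x(R')$ into $\cB_x(R)$ for all $t\ge0$. Let $z\in\cB_x(R')$, and choose $q\in P$ with $d(z,kqo)\le r$. By \eqref{eq:coarse} we have $H(kq)>R'/c\ge B+1$. Since $xkq\in\cA$, Proposition \ref{prop:expand} gives $H(kq\alpha^n)\ge H(kq)$ for all $n\ge0$. If $\beta$ is a vertex of a simplex containing $\Phi_t(z)$, then $d(g_\beta o,kq\alpha^{\lfloor t\rfloor}o)\le4r$. Hence $H(g_\beta)>R'/c^2\ge R+1$, as claimed.

 Next, $\Phi_n$ maps any given bounded subset of $\cB$ into $\cB_x(R)$ for large $n$. Indeed, since $x\in\cE$ and $G(\Q_\ell)=kP\Sigma$, there is $q\in P$ with $h(xkq)>B$. Then $H(kq\alpha^n)\to\infty$. The image of the bounded set under $\Phi_n$ stays within a fixed distance of $kq\alpha^no$, so \eqref{eq:coarse} applies.

 Now let $\gamma$ be a reduced singular cycle in $\cB_x(R')$. As $\cB$ is contractible, $\gamma$ bounds a chain $\gamma'$ in $\cB$. In $\cB_x(R)$ the cycle $\gamma$ is homologous to $\Phi_n\gamma$, and for large $n$ the latter bounds the chain $\Phi_n\gamma'$ there.
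\end{proof}

We use sheaves on $\cX$ with values in $\mathcal{D}(\Z)$. By \cite[\S7.3.4]{Lur}, to give such a sheaf $\cF$ is to give a contravariant functor $A\mapsto\cF(A)$ on closed subsets which vanishes on $\varnothing$, satisfies Mayer--Vietoris, and whose value at $A$ is the colimit of its values on the closed neighborhoods of $A$. Global sections commute with direct sums. For an open subset $U$, let $\Z_U$ be the extension by zero of the constant sheaf, and put $H^*_c(U,\cF)=H^*(\cX,\Z_U\otimes\cF)$. This is the cohomology of the fiber of $\cF(\cX)\to\cF(\cX\setminus U)$.

\begin{prop}\label{prop:vanish}
 Let $\cF$ be such a sheaf. Assume that for every $R$ there is $R'\ge R$ such that
 \[
  H^*_c(\cU(R')g^{-1},\cF)\longrightarrow H^*_c(\cU(R)g^{-1},\cF)
 \]
 is zero for all $g\in G'$. Then $H_c^*(\cE,\cF)=0$.
\end{prop}

\begin{proof}
 For a simplex $\sigma$ of $\cB$, let $\cU_\sigma(R)$ be the intersection of the sets $\cU(R)g_\beta^{-1}$ over the vertices $\beta$ of $\sigma$. Orient the simplices, and form the bounded complex of sheaves
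 \[
  \mathcal{C}(R)=\Bigl[\cdots\to\bigoplus_{\dim\sigma=1}\Z_{\cU_\sigma(R)}\to\bigoplus_{\dim\sigma=0}\Z_{\cU_\sigma(R)}\to\Z_{\cE}\Bigr].
 \]
 Its stalk at $x\in\cE$ is the augmented chain complex of $\cB_x(R)$, and its other stalks vanish. By Lemma \ref{lem:building}, the map $\mathcal{C}(R')\to\mathcal{C}(R)$ is zero on cohomology sheaves for large $R'$. A composite of $\dim\cB+2$ such maps is zero in the derived category. Therefore the system $H^*(\cX,\mathcal{C}(R)\otimes\cF)$ is pro-zero.

 On the other hand, the elements $g_\beta^{-1}g_{\beta'}$, for adjacent vertices $\beta$ and $\beta'$, lie in a compact set. Given $R$, \eqref{eq:distort} thus provides $R_1$ such that $\cU_\beta(R_1)\subset\cU_\sigma(R)$ whenever $\beta$ is a vertex of $\sigma$. Let $R_2$ be attached to $R_1$ by the hypothesis. The inclusions
 \[
  \cU_\sigma(R_2)\subset\cU_\beta(R_2)\subset\cU_\beta(R_1)\subset\cU_\sigma(R)
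 \]
 show that $\bigoplus_{\dim\sigma=m}H^*_c(\cU_\sigma(R),\cF)$ is pro-zero for each $m$.

 Pro-zero systems are stable under subobjects, quotients and extensions. The filtration of $\mathcal{C}(R)$ by its terms now shows that the constant system $H^*_c(\cE,\cF)$ is pro-zero. Hence it is zero.
\end{proof}

\subsection{Proof of main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
 For an open subgroup $K'\subset K$, let $M(K')$ be the fiber of the map in the theorem, with $T$ replaced by its pull-back to level $K'$. If $K'$ is normal in $K$, then $\Sh_{K'}\to\Sh_K$ is a torsor under a quotient $\Delta$ of $K/K'$. By (H1),
 \begin{equation}\label{eq:descent}
  M(K)=R\Gamma(\Delta,M(K')).
 \end{equation}
 So to prove $M(K)=0$ we may replace $K$ by an open normal subgroup. Fix two distinct primes different from $p$. We may assume that $T$ is a prime-to-$p$ covering, and that for each of these two primes $\ell$ we have $K=L_\ell L^\ell$. Here $L^\ell\subset G(\A^{\infty,\ell})$, and $L_\ell\subset G(\Q_\ell)$ is a pro-$\ell$ group mapping into the subgroup $K_2$ of $G^\ad(\Q_\ell)$. It suffices to show, for each of the two primes, that every element of $H^*(M(K))$ is killed by a power of $\ell$.

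 Fix one of them. We apply Section \ref{sec:orbits} to the adjoint datum, with $K^\ell$ containing the image of $L^\ell$. Let $G'$ be the image of $G(\Q_\ell)$ in $G^\ad(\Q_\ell)$. It has finite index, since the first Galois cohomology of the center is finite. Choose open normal subgroups $L_\ell=L(2)\supset L(3)\supset\cdots$ with trivial intersection, such that $L(n)$ maps into $K_n$. Let $T_n$ be the pull-back of $T_Z$ to level $L(n)L^\ell$. We have compatible continuous maps $\tau_n\colon T_n\to(S_n^*)^\an$. For a closed subset $A\subset\cX$ put
 \[
  \cF(A)=\varinjlim_{(n,U)}\cH(\tau_n^{-1}(U)),
 \]
 where $U$ runs through the open subsets of $(S_n^*)^\an$ containing the image of $A$. The inverse images of these $U$ form a basis of neighborhoods of $A$. By (H1) and the exactness of filtered colimits, $\cF$ is a sheaf on $\cX$.

 Clearly $\cF(\cX)=\varinjlim_n\cH(T_n)$. Suppose that $A$ is the inverse image of $Q^\an$, for a quasi-compact open subset $Q\subset S_m^\ad$. Since $Z$ is extendable, quasi-compact open subsets of $S_n^\ad$ have quasi-compact inverse images in $T_n$. So \eqref{eq:cont} gives
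 \begin{equation}\label{eq:sections}
  \cF(A)=\varinjlim_n\cH((T_n)_Q).
 \end{equation}
 This applies to the complement of each $\cU(R)g^{-1}$. By Theorem \ref{thm:pg}, it also applies to the complement of $\cE$.

 Let us check the hypothesis of Proposition \ref{prop:vanish}. Given $R$, apply Proposition \ref{prop:collar} to $Z$. We get a quasi-compact open subset $W\subset\Sh^\ad_{K,\C_p}$ containing the inverse image of $\{h\le R\}$. Choose $R'$ such that $W$ lies in the inverse image of $\{h\le R'\}$. Let $g\in G(\Q_\ell)$, and let $n$ be so large that $g^{-1}L(n)g\subset L_\ell$. The composite
 \[
  T\times_{\Sh_K}\Sh_{L(n)L^\ell}\longrightarrow\Sh_{L(n)L^\ell,\C_p}\xrightarrow{\ [g]\ }\Sh_{K,\C_p}
 \]
 is a prime-to-$p$ covering, because $L_\ell$ is pro-$\ell$. As $Z$ is Hecke stable, its inverse image under this composite is $T_n$. By the choice of $W$, the restriction from $T_n$ to its part lying over $W$ induces an isomorphism on $\cH$. This part lies between the loci $h(xg)\le R$ and $h(xg)\le R'$ of $T_n$. Passing to the colimit over $n$ and using \eqref{eq:sections}, we see that
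 \[
  H^*_c(\cU(R')g^{-1},\cF)\longrightarrow H^*_c(\cU(R)g^{-1},\cF)
 \]
 factors through zero. Note that $R'$ does not depend on $g$.

 Proposition \ref{prop:vanish} and \eqref{eq:sections} now give
 \[
  \varinjlim_nH^*\bigl(M(L(n)L^\ell)\bigr)=H^*_c(\cE,\cF)=0.
 \]
 Thus every element of $H^*(M(K))$ dies at some level $L(n)L^\ell$. By \eqref{eq:descent} and corestriction, it is killed by the order of $L_\ell/L(n)$, which is a power of $\ell$.
\end{proof}

\section{Applications}
\subsection{Nearby cycle cohomology}
\begin{thm}\label{thm:nearby}
 For every Shimura datum, every $p$ and every neat $K$, a N\'eron--Ogg--Shafarevich model of $\Sh_K$ exists. Let $\sS$ be any such model. Let $\cL$ be a locally constant sheaf of finite abelian groups of order prime to $p$ on $\Sh_{K,\Fb}$, which is trivialized over $\C_p$ by a surjective admissible covering. Then the canonical maps
 \[
  H^i(\Sh_{K,\Fb},\cL)\to H^i(\sS_{\vb},R\psi\cL),\qquad
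  H^i_c(\sS_{\vb},R\psi\cL)\to H^i_c(\Sh_{K,\Fb},\cL)
 \]
 are isomorphisms. The same holds for automorphic $\overline{\F}_\ell$-, $\Z_\ell$- and $\overline{\Q}_\ell$-sheaves with $\ell\neq p$.
\end{thm}

\begin{proof}
 Take a flat projective model of the minimal compactification. After a blow-up centered in the special fiber, $\Sh_K^\pg$ is the inverse image under specialization of an open subset $U$ of the special fiber \cite[Lemma 4.4]{BL}. No boundary point specializes into $U$, so the closure of the boundary misses $U$. Remove this closure, and the complement of $U$ in the special fiber. The result is a N\'eron--Ogg--Shafarevich model.

 For any such model $\sS$, the rigid generic fiber of its formal completion is a quasi-compact open subset of $\Sh_K^\ad$ with the same classical points as $\Sh_K^\pg$. So the two are equal. By the comparison theorems \cite[Theorems 3.5.13 and 3.8.1]{Hub96}, the first map is the restriction
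 \[
  H^i(\Sh^\ad_{K,\C_p},\cL)\longrightarrow H^i(\Sh^\pg_{K,\C_p},\cL).
 \]
 Each connected component of each term of the \v{C}ech nerve of the trivializing covering is an admissible covering on which $\cL$ is constant. So this restriction is an isomorphism, by Theorem \ref{thm:main}, Example \ref{exa:theories} i) and descent.

 For the second map we may assume by d\'evissage that $\cL$ is an $\F_\ell$-sheaf. Choose a compactification $j\colon\sS\to\overline{\sS}$ over $\cO_F$. Let $\iota\colon\partial\to\overline{\sS}_{\vb}$ be the complement of $\sS_{\vb}$. The cone of the second map, at the level of complexes, is $R\Gamma(\partial,\iota^*R\psi j_!\cL)$. Nearby cycles commute with Verdier duality $\mathbb{D}$ \cite[Th\'eor\`eme 4.2]{Ill}. Hence the dual of this cone is $R\Gamma(\partial,\iota^!R\psi Rj_*\mathbb{D}\cL)$. This is the fiber of the first map for $\mathbb{D}\cL$, a shift and twist of $\cL^\vee$, and so it vanishes.

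 An automorphic $\ell$-adic sheaf is built from a projective system of finite sheaves, each of which becomes constant at some level. The cohomology groups of these finite sheaves are finite. The last assertion follows by passing to the limit and extending scalars.
\end{proof}

\subsection{Motives and de Rham cohomology}
\begin{cor}
 For every admissible covering $T$ of $\Sh_{K,\C_p}$, the inclusion $T^\pg\subset T^\ad$ induces an isomorphism of motives in $\mathcal{D}^{\mathrm{eff}}_{\mathrm{mot}}(\C_p)$, and a bijection on connected components.
\end{cor}

\begin{proof}
 The motive of an analytic space $V$ corepresents the functor $\cH\mapsto\cH(V)$ on $\mathcal{D}^{\mathrm{eff}}_{\mathrm{mot}}(\C_p)$. So the first assertion follows from Theorem \ref{thm:main}, Example \ref{exa:theories} ii) and Yoneda's lemma. For the second, apply the theorem to $H^0(-,\F_\ell)$.
\end{proof}

\begin{cor}
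 Let $\Sh^{\pg,\dagger}_{K,\C_p}$ be the potentially good reduction locus with the dagger structure induced by $\Sh_K$. Restriction gives isomorphisms
 \[
  H^i_{\mathrm{dR}}(\Sh_K)\otimes_F\C_p\cong H^i_{\mathrm{dR}}(\Sh^{\pg,\dagger}_{K,\C_p}).
 \]
 If $\sS$ is a smooth N\'eron--Ogg--Shafarevich model, both sides are isomorphic to the rigid cohomology $H^i_{\mathrm{rig}}(\sS_{\vb}/\C_p)$.
\end{cor}

\begin{proof}
 The algebraic and analytic de Rham cohomology of a smooth variety agree \cite{Kie}. The first assertion then follows from Theorem \ref{thm:main} and Example \ref{exa:theories} iii). If $\sS$ is smooth, the right hand side is rigid cohomology by definition, computed in the formal completion of a compactification of $\sS$.
\end{proof}

\subsection{Necessity of the prime-to-$p$ conditions}
In both examples $p$ is odd, $\Sh_K$ is the modular curve of full level $4$, and $\sS$ is its usual smooth model.

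\begin{exa}
 Theorem \ref{thm:nearby} fails for $\cL=\F_p$. We have $R^0\psi\F_p=\F_p$, so $H^1(\sS_{\vb},R\psi\F_p)$ contains $H^1(\sS_{\vb},\F_p)$. This group is infinite by Artin--Schreier theory, as $\sS_{\vb}$ is an affine curve. But $H^1(\Sh_{K,\Fb},\F_p)$ is finite.
\end{exa}

\begin{exa}
 Theorem \ref{thm:main} fails for a cyclic covering of degree $p$. Each component of $\Sh_{K,\C_p}$ is a Galois \'etale covering of the Legendre line $\lambda\neq0,1,\infty$. The potentially good reduction locus is the inverse image of $\lvert\lambda\rvert=\lvert1-\lambda\rvert=1$. Let $T_0$ be the covering $u^p=\lambda$ of the Legendre line, and $T$ its pull-back to $\Sh_{K,\C_p}$.

 Suppose that the theorem held for $T$ and $\F_\ell$-coefficients. By Galois descent, $T_0$ would then have the same cohomology as its subspace $\lvert u\rvert=\lvert1-u\rvert=1$. However, $T_0$ is a projective line with $p+2$ points removed, so its $H^1$ has dimension $p+1$. The $H^1$ of the subspace has dimension $2$.
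\end{exa}

\end{document}
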